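\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rS}{\mathbb{S}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title[4D ancient solutions with WPIC]{Four-dimensional ancient Ricci flows with nonnegative isotropic curvature have nonnegative curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cao and Xie proved that a 4-dimensional complete ancient solution to the Ricci flow with nonnegative isotropic curvature (WPIC) has 2-nonnegative Ricci curvature, and asked whether its curvature operator must be nonnegative. In this paper, we show that the answer is yes. No curvature bound, noncollapsing or uniform pinching is assumed. The result follows from a Hamilton--Ivey type estimate, with universal constants and the optimal logarithmic rate, for all complete 4D Ricci flows whose isotropic curvature is bounded from below. As applications, we obtain the sharp bound $|Rm|\le R/2$ for ancient solutions with WPIC and refine the classification of 4D gradient steady Ricci solitons with WPIC.
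\end{abstract}
\maketitle

\section{Introduction}

A solution $g(t)$ to the Ricci flow
\[
\pa_t g=-2Rc
\]
on a manifold $M^n$ is called a {\em complete ancient solution} if it exists for $-\infty<t\le 0$ and each metric $g(t)$ is complete. Blow-up limits at singularities are of this kind, and so are the flows generated by gradient shrinking and steady Ricci solitons. Much of the theory of ancient solutions, starting with Hamilton's Harnack inequality \cite{Ha93} and Perelman's work on $\kappa$-solutions \cite{Pe}, was built on the assumption that the curvature operator $Rm$ is nonnegative. It is therefore useful to know when this assumption holds automatically.

In dimension $n=3$, it always does. For blow-up limits of compact flows, this follows from the pinching estimate of Hamilton \cite{Ha95} and Ivey \cite{Iv}. B.-L. Chen \cite{Ch} localized the pinching argument and obtained $Rm\ge0$ for every complete ancient solution; see also Chen--Xu--Zhang \cite{CXZ}. For $n\ge4$, non-flat Ricci-flat metrics show that some hypothesis is needed.

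On an oriented 4-manifold, the splitting $\wedge^2=\wedge^+\oplus\wedge^-$ into self-dual and anti-self-dual forms gives
\begin{equation}\label{eq:blocks}
Rm=\begin{pmatrix}A&B\\ B^t&C\end{pmatrix},\qquad \tr A=\tr C=\frac R4,
\end{equation}
where $R$ is the scalar curvature and $B$ represents the traceless Ricci tensor. Let $A_1\le A_2\le A_3$ and $C_1\le C_2\le C_3$ be the eigenvalues of $A$ and $C$. The least isotropic curvature at a point, in the sense of Micallef and Moore \cite{MM}, is a fixed positive multiple of
\[
\min\{A_1+A_2,\ C_1+C_2\}.
\]
The metric has {\em positive isotropic curvature} (PIC) if this number is positive everywhere, and {\em nonnegative isotropic curvature} (WPIC) if it is nonnegative everywhere. A PIC metric has {\em uniformly} PIC if this number is at least a fixed positive multiple of $|Rm|$.

Hamilton \cite{Ha97} proved a pinching estimate for compact 4-manifolds with PIC, on which their classification by Chen--Zhu \cite{CZ} and Chen--Tang--Zhu \cite{CTZ} rests. Under the uniformly PIC assumption, Brendle \cite{Br14} obtained $Rm>0$ for non-flat, noncollapsed 4D steady solitons, and Cho and Li \cite{CL} obtained $Rm\ge0$ for all 4D complete ancient solutions. For the classification of noncompact, noncollapsed ancient solutions with uniformly PIC, and for pinching in higher dimensions, see \cite{BN,Br19,CL} and the recent papers of Cho \cite{Cho} and Brendle--Tsiamis \cite{BT}. Hamilton's cones have also been studied on noncompact manifolds by Ding--Huang--Peng \cite{DHP}. However, the uniformly PIC condition rules out $\rS^2\times\R^2$, all K\"ahler surfaces, and even the positively curved steady solitons of Lai \cite{Lai}.

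Without uniformity, $Rm\ge0$ was known in special cases. Li, Ni and Wang \cite{LNW} classified 4D gradient shrinking solitons with WPIC, and the K\"ahler case was treated in \cite{LN} and \cite[Lemma 4.6]{CL}. In a related direction, Bamler, Cabezas-Rivas and Wilking \cite{BCW} and Li and Ni \cite{LN} showed that the stronger condition of weakly PIC1 improves to weakly PIC2 on ancient solutions. For general 4D complete ancient solutions with WPIC, Cao and Xie proved that $A\ge0$ and $C\ge0$ \cite{CX1}, and then that $Rc$ is 2-nonnegative and $|Rm|\le R$ \cite[Theorem 1.1]{CX2}. They asked \cite[Question 6.1]{CX2} whether PIC, or WPIC, forces $Rm\ge0$; the question was first raised by Cao in 2018.

Our main result answers this question under the weaker of the two hypotheses.

\begin{thm}\label{thm:ancient}
Let $(M^4,g(t))$, $-\infty<t\le0$, be a complete ancient solution to the Ricci flow with nonnegative isotropic curvature. Then
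\[
Rm\ge0\qquad\text{on } M^4\times(-\infty,0].
\]
In particular, $0\le Rc\le\frac12Rg$ and $|Rm|\le\frac12R$.
\end{thm}

\begin{rmk}
Here $|Rm|$ is the Hilbert--Schmidt norm of the matrix \eqref{eq:blocks}. All of these bounds are attained on $\rS^2\times\R^2$. By \cite[Proposition 5.1]{CX2}, it is enough to assume $A_2\ge0$ and $C_2\ge0$. A hypothesis on one block alone does not suffice, since the static Eguchi--Hanson solution has $A=0$.
\end{rmk}

We deduce Theorem \ref{thm:ancient} from the following 4-dimensional Hamilton--Ivey estimate, which applies to flows that need not be ancient or have WPIC.

\begin{thm}\label{thm:HI}
Let $(M^4,g(t))$, $0\le t\le T$, be a complete solution to the Ricci flow, possibly with unbounded curvature. Suppose that, for some constant $K\ge0$,
\begin{equation}\label{eq:K}
A_1+A_2\ge-K\quad\text{and}\quad C_1+C_2\ge-K\qquad\text{on }M^4\times[0,T].
\end{equation}
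Then, for every integer $k\ge100$ and every $t\in(0,T]$,
\begin{equation}\label{eq:HIk}
Rm\ge-\left[\frac{75}{k}\,R+2^{k+1}\Big(K+\frac1t\Big)\right]I.
\end{equation}
Consequently, wherever $R\ge2^{200}(K+t^{-1})$,
\begin{equation}\label{eq:HIlog}
Rm\ge-\frac{110\,R}{\log\big(R/(K+t^{-1})\big)}\,I.
\end{equation}
\end{thm}

\begin{rmk}
The constants in Hamilton's estimate \cite{Ha97} depend on how uniformly PIC the initial metric is, while those above are universal. We have not tried to optimize them, but the rate $R/\log R$ is optimal; see Proposition \ref{prop:sharp}.
\end{rmk}

Next, we turn to gradient steady Ricci solitons, $Rc+\na^2f=0$. In the classification \cite[Theorem 1.2]{CX2}, the first alternative is that the soliton has PIC and 2-positive Ricci curvature. We can now replace it by $Rm>0$.

\begin{cor}\label{cor:steady}
Let $(M^4,g,f)$ be a complete, non-flat, gradient steady Ricci soliton with WPIC. Then one of the following holds:
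\begin{itemize}
\item[(i)] $Rm>0$, and $M^4$ is diffeomorphic to $\R^4$;
\item[(ii)] the universal cover is K\"ahler, and $Rm>0$ on real $(1,1)$-forms;
\item[(iii)] the universal cover is $N^3\times\R$, $\Sigma_1\times\Sigma_2$ or $\Sigma_1\times\R^2$, where $N^3$ is a gradient steady soliton with positive sectional curvature and $\Sigma_1,\Sigma_2$ are cigar solitons.
\end{itemize}
\end{cor}

Very recently, building on a symmetry theorem of Fang \cite{F1}, Deng \cite{De} classified the 4D noncollapsed steady solitons with nonnegative sectional curvature; see also Fang \cite{F2}. Combining his theorem with ours gives the following extension of Brendle's rigidity theorem \cite{Br14} from uniformly PIC to WPIC. It is the only result here that depends on these preprints.

\begin{cor}\label{cor:kappa}
A complete, non-flat, 4-dimensional gradient steady Ricci soliton with WPIC which is $\kappa$-noncollapsed at all scales is, up to scaling, the 4D Bryant soliton, the product of the 3D Bryant soliton with $\R$, or one of Lai's $\mathbb Z_2\times\mathrm O(3)$-invariant solitons.
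\end{cor}

The main new idea is in how we measure the failure of $Rm\ge0$. We keep $A$ and $C$ fixed, and let $\ell$ be the Hilbert--Schmidt norm of the smallest change in $B$ that makes the matrix \eqref{eq:blocks} nonnegative. When $A$ and $C$ are positive, convex duality shows that the reaction terms of the Ricci flow make $\ell/R$ strictly decrease wherever it is positive, with no assumption on the ratios of their eigenvalues. The computation comes down to an elementary inequality, whose leading part is the one found by Anderson and Chow \cite{AC} for the linearized Ricci flow in dimension three.

The paper is organized as follows. Section 2 fixes the notation and recalls Chen's maximum principle. Section 3 contains the algebraic estimate for $\ell$. In Section 4, we prove Theorems \ref{thm:HI} and \ref{thm:ancient}, and in Section 5 the two corollaries. In Section 6, we discuss the sharpness of \eqref{eq:HIlog} and the problem in higher dimensions.

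\section{Preliminaries}

All manifolds are connected and all flows are smooth. Passing to a double cover if necessary, we assume in Sections 2--4 that $M^4$ is oriented. We write $\Box=\pa_t-\Delta$. For matrices, $\langle D,E\rangle=\tr(D^tE)$ and $|D|^2=\langle D,D\rangle$.

\subsection{Curvature evolution in dimension four}

We normalize $Rm$ to be the identity on the unit sphere. Let $\mathcal S$ be the space of symmetric $6\times6$ matrices, written in $3\times3$ blocks as
\[
[A,B,C]:=\begin{pmatrix}A&B\\ B^t&C\end{pmatrix}.
\]
Let $D^\sharp$ denote the cofactor matrix of a $3\times3$ matrix $D$. For $Z=[A,B,C]$, put
\begin{equation}\label{eq:Q}
\begin{split}
Q(Z)&=Z^2+2[A^\sharp,B^\sharp,C^\sharp]\\
&=[A^2+2A^\sharp+BB^t,\ AB+BC+2B^\sharp,\ C^2+2C^\sharp+B^tB].
\end{split}
\end{equation}
The group $\SO(3)\times\SO(3)$ acts on $\mathcal S$ by conjugation, and $Q$ is equivariant. Below, ``invariant'' refers to this action.

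An oriented orthonormal frame $\{v_i\}$ determines bases $\frac1{\sqrt2}(\omega_i\pm\star\omega_i)$ of $\wedge^\pm$, where $(\omega_1,\omega_2,\omega_3)=(v_2\wedge v_3,v_3\wedge v_1,v_1\wedge v_2)$. In this way we regard $Rm$ as an element of $\mathcal S$.

\begin{lem}\textup{\bf (Hamilton \cite{Ha86})}\label{lem:Ham}
Along a 4-dimensional Ricci flow, in frames evolving by $\pa_tv_i=Rc(v_i)$, we have $\Box Rm=2Q(Rm)$. In particular, $s:=\tr A=R/4$ satisfies
\begin{equation}\label{eq:s}
\tfrac12\Box s=s^2+|B|^2.
\end{equation}
\end{lem}

We say that a continuous function $u$ satisfies $\Box u\le b$ at a point {\em in the barrier sense} if there is a smooth function $\underline u\le u$ on a space-time neighborhood such that $\underline u=u$ and $\Box\underline u\le b$ at that point.

Let $\Phi$ be an invariant convex function on an invariant open convex subset of $\mathcal S$, and let the linear functional $\Lambda$ be a subgradient of $\Phi$ at $Rm(x,t)$. Then
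\begin{equation}\label{eq:barrier}
\tfrac12\Box\,\Phi(Rm)\le\Lambda(Q(Rm))
\end{equation}
at $(x,t)$ in the barrier sense. To see this, extend the frame by parallel transport along radial geodesics from $x$, and then in time as in Lemma \ref{lem:Ham}. The function $\Phi(Rm(x,t))+\Lambda(Rm-Rm(x,t))$ is the required barrier.

\subsection{Chen's maximum principle}

The next lemma is a finite-time form of the localization argument in \cite{Ch}; compare \cite[Corollary 2.4]{CL}. Since we need the dependence on time, we give the proof.

\begin{lem}\textup{\bf (Chen \cite{Ch})}\label{lem:Chen}
Let $(M^4,g(t))$, $t_0\le t\le T$, be a complete Ricci flow, let $u$ be continuous on $M\times[t_0,T]$, and let $c>0$ and $m\ge0$. Suppose that $\Box u\le-cu^2$ in the barrier sense at every point where $t>t_0$ and $u>m$. Then, for $t>t_0$,
\[
u\le\max\Big\{m,\ \frac1{c(t-t_0)}\Big\}.
\]
\end{lem}

\begin{proof}
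We may take $t_0=0$. Fix $(x_*,t_*)$ with $t_*>0$ and $u(x_*,t_*)>m$. Choose $r_0>0$ such that $Rc\le3r_0^{-2}g$ on $B_{g(t)}(x_*,r_0)$ for $0\le t\le t_*$, and let $d=d_{g(t)}(x_*,\cdot)$. By \cite[Lemma 8.3(a)]{Pe}, at each point with $d\ge r_0$, the function $d$ has a smooth upper barrier $\bar d$ with $|\na\bar d|=1$ and $\Box\bar d\ge-\beta$ at that point, where $\beta=6/r_0$.

Take a smooth nonincreasing function $\psi$ with $\psi=1$ on $(-\infty,\frac12]$, $\psi=0$ on $[1,\infty)$, and $|\psi''|+2(\psi')^2/\psi\le c_0$ where $\psi>0$. For $r>2(r_0+\beta t_*)$, set $\phi=\psi((d+\beta t)/r)$. By completeness, $\phi$ has compact support in $M\times[0,t_*]$, and $\phi=1$ near $\{d\le r_0\}$. Hence, at each point where $\phi>0$, it has a smooth lower barrier $\underline\phi$ with
\[
\Box\underline\phi+2|\na\underline\phi|^2/\phi\le c_0r^{-2}.
\]

Consider a maximum point of $t\phi u$ on $M\times[0,t_*]$. There $t\phi u\ge t_*u(x_*,t_*)$, so $t>0$, $\phi>0$ and $u>m$. The function $t\underline\phi\,\underline u$ has a local maximum at the same point. Thus $\na\underline u=-u\na\underline\phi/\phi$ there, and
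\[
0\le\Box(t\underline\phi\,\underline u)\le\phi u-ct\phi u^2+c_0r^{-2}tu.
\]
It follows that $ct_*u(x_*,t_*)\le ct\phi u\le1+c_0t_*r^{-2}$. Now let $r\to\infty$.
\end{proof}

\section{The algebraic pinching estimate}

\subsection{An elementary inequality}

\begin{lem}\label{lem:scalar}
Let $s>0$ and $p,e\in\R^3$. Suppose that $p_1+p_2+p_3\le s$, and that $e_1,e_2,e_3$ are all nonnegative or all nonpositive. Then
\begin{equation}\label{eq:scalar}
4(p_1e_2e_3+p_2e_3e_1+p_3e_1e_2)+6e_1e_2e_3\le|e|^2\Big(s+\frac{|p+e|^2}{s}\Big).
\end{equation}
\end{lem}

\begin{proof}
We may assume $e\ne0$. Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of $e_1,e_2,e_3$, and set
\[
\tau=\frac{3\sigma_3}{\sigma_1}\ge0,\qquad w=(2e_2e_3-\tau,\ 2e_3e_1-\tau,\ 2e_1e_2-\tau).
\]
We claim that
\begin{equation}\label{eq:w}
|w|^2+2\tau|e|^2\le|e|^4.
\end{equation}
Both sides are even and symmetric in $e$, so in proving \eqref{eq:w} we may assume $e_1\ge e_2\ge e_3\ge0$. From $|e|^2=\sigma_1^2-2\sigma_2$ and $|w|^2=4\sigma_2^2-8\sigma_1\sigma_3-4\tau\sigma_2+3\tau^2$, we get
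\begin{align*}
\sigma_1^2\big(|e|^4-|w|^2-2\tau|e|^2\big)
&=\sigma_1^6-4\sigma_1^4\sigma_2+2\sigma_1^3\sigma_3+24\sigma_1\sigma_2\sigma_3-27\sigma_3^2\\
&=F+(\sigma_1^2+\sigma_2)\,G,
\end{align*}
where
\begin{align*}
F&=\sigma_1^2\sigma_2^2-4\sigma_2^3-4\sigma_1^3\sigma_3+18\sigma_1\sigma_2\sigma_3-27\sigma_3^2,\\
G&=\sigma_1^4-5\sigma_1^2\sigma_2+4\sigma_2^2+6\sigma_1\sigma_3.
\end{align*}
Here $F=\prod_{i<j}(e_i-e_j)^2\ge0$ is the discriminant, and $G$ is Schur's quartic:
\[
G=(e_1-e_2)\big[e_1^2(e_1-e_3)-e_2^2(e_2-e_3)\big]+e_3^2(e_1-e_3)(e_2-e_3)\ge0.
\]
This proves \eqref{eq:w}.

Since $w\cdot e=6\sigma_3-\tau\sigma_1=3\sigma_3$, the left side of \eqref{eq:scalar} equals
\[
2w\cdot(p+e)+2\tau(p_1+p_2+p_3)\le\frac{|e|^2|p+e|^2}{s}+\frac{s|w|^2}{|e|^2}+2\tau s.
\]
By \eqref{eq:w}, the sum of the last two terms is at most $s|e|^2$.
\end{proof}

\begin{rmk}
When $s=p_1+p_2+p_3$, the part of \eqref{eq:scalar} that is quadratic in $e$ is the algebraic inequality of Anderson and Chow \cite{AC}, with $p_i$ the principal sectional curvatures of a 3-manifold. That inequality can be an equality on $\rS^3$ and on $\rS^2\times\R$, so we need to control the higher-order terms as well.
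\end{rmk}

\subsection{The function $\ell$}

On the open convex cone $\mathcal U=\{[A,B,C]\in\mathcal S: A>0,\ C>0\}$, define
\begin{equation}\label{eq:ell}
\ell([A,B,C])=\min\big\{|E| : E\in\R^{3\times3},\ [A,B-E,C]\ge0\big\}.
\end{equation}
The admissible $E$ form a closed set containing $B$, so the minimum is attained. If $E$ and $E'$ are admissible for $Z$ and $Z'$, then $E+E'$ is admissible for $Z+Z'$. As $\ell$ is positively homogeneous of degree one, it is therefore convex, and hence continuous. It is also invariant. The eigenvalues of $[0,E,0]$ have absolute value at most $|E|$, so
\begin{equation}\label{eq:ellbasic}
0\le\ell(Z)\le|B|\qquad\text{and}\qquad Z\ge-\ell(Z)I.
\end{equation}

\begin{prop}\label{prop:key}
Let $Z=[A,B,C]$ satisfy $A\ge\alpha I$ and $C\ge\alpha I$ for some $\alpha>0$, and $\tr A=\tr C=s$. Suppose that $\ell:=\ell(Z)>0$, and let $\Lambda$ be a subgradient of the function \eqref{eq:ell} at $Z$. Then
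\begin{itemize}
\item[(a)] $\Lambda([0,B,0])\ge0$ and $0\le-\Lambda(I)\le\sqrt{3s/\alpha}$;
\smallskip
\item[(b)] $\displaystyle\Lambda(Q(Z))\le\Big(s+\frac{|B|^2}{s}\Big)\ell-\frac{\ell^2}{\sqrt3}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $E$ attain the minimum in \eqref{eq:ell}, and write
\[
P=B-E,\qquad S=[A,P,C]\ge0,\qquad\hat E=[0,E,0],
\]
so that $Z=S+\hat E$ and $|E|=\ell$.

\smallskip
{\bf Step 1: The form of $\Lambda$.} By homogeneity, $\Lambda(Z)=\ell$ and $\Lambda(Z')\le\ell(Z')$ for all $Z'\in\mathcal U$. Write
\[
\Lambda(Z')=-\frac1{2\ell}\tr(VZ'),\qquad V=[X,-H,Y]\in\mathcal S.
\]
Since $\ell(Z')=0$ for all $Z'>0$, we have $V\ge0$. Taking $Z'=[\ep I,H,\ep I]$ and letting $\ep\to0$ gives $|H|^2/\ell\le|H|$, so $|H|\le\ell$. Therefore
\[
\ell=\Lambda(Z)=-\frac{\tr(VS)}{2\ell}+\frac{\langle H,E\rangle}{\ell}\le0+\ell.
\]
Equality forces $H=E$ and $\tr(VS)=0$. As $V$ and $S$ are nonnegative, we conclude that
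\begin{equation}\label{eq:SV}
V=[X,-E,Y]\ge0,\qquad SV=VS=0.
\end{equation}

\smallskip
{\bf Step 2: Proof of (a).} Since $V\ge0$, we have $-\Lambda(I)\ge0$ and
\[
\Lambda([0,B,0])=\ell-\Lambda([A,0,C])\ge\ell.
\]
The four blocks of $SV=0$ read
\[
AX=PE^t,\qquad AE=PY,\qquad P^tX=CE^t,\qquad P^tE=CY.
\]
Hence $XAX=XPE^t=ECE^t$ and $YCY=YP^tE=E^tAE$. Using $A\ge\alpha I$ and $C\le sI$, we find
\[
(\tr X)^2\le3|X|^2\le\frac3\alpha\tr(XAX)\le\frac{3s}{\alpha}\ell^2.
\]
The same bound holds for $Y$. Since $-\Lambda(I)=(\tr X+\tr Y)/(2\ell)$, part (a) follows.

\smallskip
{\bf Step 3: Proof of (b).} By the singular value decomposition and the fact that $\mathrm O(3)=\pm\SO(3)$, after conjugating by an element of $\SO(3)\times\SO(3)$ we may assume $E=\operatorname{diag}(e_1,e_2,e_3)$, with the $e_i$ all nonnegative or all nonpositive. The matrices $A$, $P$ and $C$ need not be diagonal. Put $p_i=P_{ii}$. From $S\ge0$ and $V\ge0$ we obtain $2p_i\le A_{ii}+C_{ii}$ and $2|e_i|\le X_{ii}+Y_{ii}$. In particular,
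\begin{equation}\label{eq:p}
p_1+p_2+p_3\le s,\qquad|p+e|^2=\sum_iB_{ii}^2\le|B|^2.
\end{equation}

We estimate the two terms of $Q(Z)$ in \eqref{eq:Q} separately. By \eqref{eq:SV},
\begin{equation}\label{eq:square}
\tr(VZ^2)=\tr(V\hat E^2)=\sum_i(X_{ii}+Y_{ii})e_i^2\ge2\sum_i|e_i|^3\ge\frac{2}{\sqrt3}\,\ell^3.
\end{equation}

Next, $S\ge0$ implies $[A^\sharp,P^\sharp,C^\sharp]\ge0$, as observed by Hamilton \cite{Ha86}. Indeed, if $S$ is the Gram matrix of vectors $x_1,x_2,x_3,y_1,y_2,y_3$, then $[A^\sharp,P^\sharp,C^\sharp]$ is the Gram matrix of
\[
x_2\wedge x_3,\quad x_3\wedge x_1,\quad x_1\wedge x_2,\quad y_2\wedge y_3,\quad y_3\wedge y_1,\quad y_1\wedge y_2.
\]
Since $B=P+E$ with $E$ diagonal, $(B^\sharp-P^\sharp)_{11}=p_2e_3+p_3e_2+e_2e_3$, and similarly for the other diagonal entries. Thus
\begin{equation}\label{eq:sharp}
\begin{split}
-\tr\big(V[A^\sharp,B^\sharp,C^\sharp]\big)
&=-\tr\big(V[A^\sharp,P^\sharp,C^\sharp]\big)+2\langle E,B^\sharp-P^\sharp\rangle\\
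&\le4(p_1e_2e_3+p_2e_3e_1+p_3e_1e_2)+6e_1e_2e_3\\
&\le\Big(s+\frac{|B|^2}{s}\Big)\ell^2,
\end{split}
\end{equation}
where the last step uses Lemma \ref{lem:scalar} and \eqref{eq:p}. Finally,
\[
\ell\,\Lambda(Q(Z))=-\tfrac12\tr(VZ^2)-\tr\big(V[A^\sharp,B^\sharp,C^\sharp]\big),
\]
so (b) follows from \eqref{eq:square} and \eqref{eq:sharp}.
\end{proof}

\section{Curvature pinching and 4D ancient solutions with WPIC}

In this section, we prove Theorems \ref{thm:HI} and \ref{thm:ancient}. We start with two rough bounds. They are finite-time counterparts of \cite[Proposition 3.1]{CX1} and of the curvature bound in \cite[Theorem 1.1]{CX2}, and are proved by the same method.

\begin{lem}\label{lem:rough}
Under the assumptions of Theorem \ref{thm:HI}, for $0<t\le T$ and $s=R/4$,
\begin{itemize}
\item[(a)] $\min\{A_1,C_1\}\ge-\max\{K,\ 1/(2t)\}$;
\smallskip
\item[(b)] $|B|\le3s+\max\{13K,\ 10/t\}$.
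\end{itemize}
\end{lem}

\begin{proof}
(a) The function $u=-A_1$ is convex in $Rm$. Where $u>K$, condition \eqref{eq:K} gives $A_3\ge A_2>0$. So \eqref{eq:barrier} yields
\[
\tfrac12\Box u\le-A_1^2-2A_2A_3\le-u^2
\]
there, and Lemma \ref{lem:Chen} applies with $c=2$. The argument for $C_1$ is the same.

(b) The function $u=|B|-3s$ is also convex in $Rm$. We have $|B^\sharp|\le|B|^2/\sqrt3\le\frac34|B|^2$, and $A_3,C_3\le s+K$ by \eqref{eq:K}. As a subgradient of $|B|$, we use $B/|B|$ if $B\ne0$ and $0$ otherwise. Put $\varrho=(s^2+|B|^2)^{1/2}$. Then
\[
\tfrac12\Box u\le2(s+K)|B|+\tfrac32|B|^2-3(s^2+|B|^2)\le-\varrho^2+2K\varrho,
\]
because $2s|B|\le2s^2+\frac12|B|^2$. Moreover, $u\le\sqrt{10}\,\varrho$. Where $u>13K$, we thus have $\varrho>4K$, and hence $\Box u\le-\varrho^2\le-u^2/10$. Lemma \ref{lem:Chen} now gives (b).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:HI}]
It suffices to prove the estimates at $t=T$. After a parabolic rescaling, we may assume $K+T^{-1}=1$, so $K\le1$ and $T\ge1$. We work on $M\times[T-\frac12,T]$, where Lemma \ref{lem:rough} gives $A\ge-I$, $C\ge-I$ and $|B|\le3s+20$. Set
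\[
Z=Rm+4I=[\bar A,B,\bar C],\qquad\bar s=s+12,\qquad q=\bar s+\frac{|B|^2}{\bar s},\qquad\ell=\ell(Z).
\]
Then $\bar A\ge3I$, $\bar C\ge3I$ and $\tr\bar A=\tr\bar C=\bar s\ge9$. The function $\ell$ is continuous, and
\begin{equation}\label{eq:start}
\ell\le|B|\le3\bar s,\qquad 0<q\le10\bar s.
\end{equation}

\smallskip
{\bf Step 1: The differential inequality.} From $(\bar A-4I)^\sharp=\bar A^\sharp-4(\bar sI-\bar A)+16I$ and the same identity for $\bar C$, we obtain
\[
Q(Rm)=Q(Z)-(8\bar s-48)I-8[0,B,0].
\]
By \eqref{eq:barrier} and Proposition \ref{prop:key} with $\alpha=3$, wherever $\ell>0$ we have
\[
\tfrac12\Box\ell\le q\ell-\frac{\ell^2}{\sqrt3}+8\bar s^{3/2}
\]
in the barrier sense. On the other hand, \eqref{eq:s} gives $\frac12\Box\bar s\ge q\bar s-24\bar s$. Hence, for any constant $\ep>0$, the function $u=\ell-\ep\bar s$ satisfies
\begin{equation}\label{eq:main}
\tfrac12\Box u\le qu+24\ep\bar s+8\bar s^{3/2}-\frac{\ell^2}{\sqrt3}
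\end{equation}
in the barrier sense wherever $u>0$.

\smallskip
{\bf Step 2: Iteration.} As in \cite{Ch} and \cite{CL}, we improve the pinching constant in small steps. Let $t_k=T-2^{1-k}$.

\smallskip
\noindent{\bf Claim.} For every integer $k\ge100$,
\begin{equation}\label{eq:claim}
\ell\le\frac{300}{k}\,\bar s+2^k\qquad\text{on }M\times[t_k,T].
\end{equation}

For $k=100$, this follows from \eqref{eq:start}. Assume that it holds for some $k\ge100$, and take $\ep=300/(k+1)$. Consider a point of $M\times(t_k,T]$ at which $u=\ell-\ep\bar s>2^{k+1}$. There $\ell>\ep\bar s$ and $\ell>u>2^{k+1}$. By \eqref{eq:claim},
\[
u\le\frac{300}{k(k+1)}\,\bar s+\frac u2,\qquad\text{so}\qquad u\le\frac{600}{k(k+1)}\,\bar s\le\frac{\ep^2\bar s}{100}.
\]
Also, $\ep^3\ell\ge300^3\,2^{k+1}(k+1)^{-3}\ge300^3$. Together with \eqref{eq:start}, these inequalities give
\[
qu\le\frac{\ep^2\bar s^2}{10}\le\frac{\ell^2}{10},\qquad
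24\ep\bar s\le24\ell\le\frac{\ell^2}{10},\qquad
8\bar s^{3/2}\le\frac{8\ell^2}{(\ep^3\ell)^{1/2}}\le\frac{\ell^2}{10}.
\]
Since $\frac1{\sqrt3}-\frac3{10}>\frac14$, it follows from \eqref{eq:main} that $\Box u\le-\frac12\ell^2\le-\frac12u^2$ at every such point. By Lemma \ref{lem:Chen},
\[
u\le\max\Big\{2^{k+1},\ \frac2{t-t_k}\Big\}\qquad\text{on }M\times(t_k,T].
\]
For $t\ge t_{k+1}$ we have $t-t_k\ge2^{-k}$, and so $u\le2^{k+1}$. This is \eqref{eq:claim} for $k+1$, and the Claim is proved.

\smallskip
{\bf Step 3: Conclusion.} At time $T$, \eqref{eq:ellbasic} gives $Rm\ge-(4+\ell)I$. By the Claim,
\[
4+\ell\le4+\frac{300}{k}\Big(\frac R4+12\Big)+2^k\le\frac{75}{k}R+2^{k+1},
\]
which proves \eqref{eq:HIk}. At a point where $R\ge2^{200}$, choose $k=\lfloor\frac12\log_2R\rfloor\ge100$. Then $k\ge0.7\log R$ and $2^{k+1}\le2\sqrt R\le R/\log R$, and \eqref{eq:HIlog} follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:ancient}]
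Fix $t\le0$. For any $t_0<t$, Theorem \ref{thm:HI} applies on $[t_0,t]$ with $K=0$, and gives
\[
Rm\ge-\Big(\frac{75}{k}R+\frac{2^{k+1}}{t-t_0}\Big)I
\]
at time $t$, for every $k\ge100$. Letting first $t_0\to-\infty$ and then $k\to\infty$, we obtain $Rm\ge0$.

Consequently $Rc\ge0$ and $|Rm|\le\tr Rm=R/2$. Finally, for a unit vector $v$, the number $R/2-Rc(v,v)$ is the sum of three sectional curvatures in $v^\perp$, and is therefore nonnegative.
\end{proof}

\section{4D gradient steady Ricci solitons with WPIC}

Let $(M^4,g,f)$ be a complete gradient steady Ricci soliton with WPIC. Then $R\ge0$, and $R+|\na f|^2$ is constant \cite{Ha95}. So $\na f$ is bounded, and pulling $g$ back by its flow yields a complete solution to the Ricci flow for all $t\in\R$. By Theorem \ref{thm:ancient}, $g$ has bounded nonnegative curvature operator. In particular, $g$ is flat if it is Ricci-flat.

\begin{proof}[\bf Proof of Corollary \ref{cor:steady}]
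By Hamilton's strong maximum principle (\cite[Section 8]{Ha86}; see also \cite[Theorem 2.2.1]{CaoZhu}) and self-similarity, the image of $Rm$ is invariant under parallel transport. By the Ambrose--Singer theorem, it is the holonomy algebra. Thus $Rm$ is positive definite on the holonomy algebra. Moreover, $M$ is noncompact, since compact steady solitons are Ricci-flat. Let $\widetilde M$ be the universal cover.

\smallskip
{\bf Case 1:} $\widetilde M$ is irreducible. The soliton identity $\Delta R-\langle\na f,\na R\rangle=-2|Rc|^2$ shows that $R$ is not constant, so $\widetilde M$ is not symmetric. By Berger's theorem, its holonomy group is $\SO(4)$, $\mathrm U(2)$ or $\mathrm{SU}(2)$. The last would make $g$ Ricci-flat, and is excluded. Holonomy $\mathrm U(2)$ gives (ii). Holonomy $\SO(4)$ gives $Rm>0$, and then $M$ is diffeomorphic to $\R^4$ by the soul theorem \cite{CG}.

\smallskip
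{\bf Case 2:} $\widetilde M$ is reducible. Restricting $f$ to a slice shows that each de Rham factor is a complete gradient steady soliton. An irreducible 3-dimensional factor has holonomy $\SO(3)$, hence positive sectional curvature. A non-flat 2-dimensional factor is a cigar soliton; see \cite{BM}. This gives (iii).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:kappa}]
Deng's theorem \cite[Theorem 1.5]{De} states that a complete $\kappa$-noncollapsed 4D gradient steady Ricci soliton with nonnegative sectional curvature is, up to scaling, isometric to $\R^4$, the product of the 3D Bryant soliton with $\R$, the 4D Bryant soliton, or one of the solitons obtained from Lai's construction \cite{Lai}. Its curvature hypothesis holds by Theorem \ref{thm:ancient}.
\end{proof}

\section{Further discussions}

\subsection{Sharpness of the logarithmic rate}

\begin{prop}\label{prop:sharp}
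There exist a Ricci flow on $\rS^4\times[0,T)$ satisfying the inequalities \eqref{eq:K} for a fixed $K$, a constant $c>0$, and points $(x_j,t_j)$ with $t_j\to T$ and $R(x_j,t_j)\to\infty$, at which the least eigenvalue of $Rm$ is at most $-cR/\log R$.
\end{prop}

\begin{proof}
Angenent and Knopf \cite{AK1,AK2} constructed rotationally symmetric neckpinches $g(t)=dz^2+\psi^2g_{\rS^3}$ on $\rS^4$, where $z$ is the signed distance to the equator, such that $(T-t)|Rm|$ is bounded and
\[
\frac{\psi}{2\sqrt{T-t}}=1+\frac{\zeta^2-2}{8\theta}+o\Big(\frac1\theta\Big),\qquad\zeta=\frac{z}{\sqrt{T-t}},\quad\theta=\log\frac1{T-t},
\]
as $t\to T$, uniformly for $|\zeta|\le1$. These metrics are locally conformally flat, so $A_1+A_2=C_1+C_2=R/6$. Since the minimum of $R$ is nondecreasing in time, \eqref{eq:K} holds for some $K$.

Taking the second difference of $\psi$ at $\zeta=-1,0,1$, we find, for each $t$ near $T$, a point at which the radial sectional curvature is
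\[
-\frac{\psi_{zz}}{\psi}=-\frac{1+o(1)}{4\theta(T-t)}.
\]
At these points $R\to\infty$, by \eqref{eq:HIk} with $k=100$. As $(T-t)R$ is bounded and $y/\log y$ is increasing for large $y$, the ratio $R/\log R$ at these points is at most a constant multiple of $1/(\theta(T-t))$. The proposition follows.
\end{proof}

\subsection{Higher dimensions}

For $n\ge5$, complete ancient solutions with WPIC have 2-nonnegative Ricci curvature \cite{LN}, and noncompact, noncollapsed ones with uniformly PIC are weakly PIC2 \cite[Corollary 1.2]{BT}. Our argument relies on the decomposition \eqref{eq:blocks} and gives no information in these dimensions. We end with the corresponding question.

\medskip
\noindent{\bf Question 6.1.} Is every complete ancient solution with WPIC in dimension $n\ge5$ weakly PIC2?

\begin{thebibliography}{99}

\bibitem{AC} G. Anderson and B. Chow, {\em A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. Partial Differential Equations {\bf 23} (2005), 1--12.

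\bibitem{AK1} S. Angenent and D. Knopf, {\em An example of neckpinching for Ricci flow on $S^{n+1}$}, Math. Res. Lett. {\bf 11} (2004), 493--518.

\bibitem{AK2} S. Angenent and D. Knopf, {\em Precise asymptotics of the Ricci flow neckpinch}, Comm. Anal. Geom. {\bf 15} (2007), 773--844.

\bibitem{BCW} R. Bamler, E. Cabezas-Rivas and B. Wilking, {\em The Ricci flow under almost non-negative curvature conditions}, Invent. Math. {\bf 217} (2019), 95--126.

\bibitem{BM} J. Bernstein and T. Mettler, {\em Two-dimensional gradient Ricci solitons revisited}, Int. Math. Res. Not. (2015), 78--98.

\bibitem{Br14} S. Brendle, {\em Rotational symmetry of Ricci solitons in higher dimensions}, J. Differential Geom. {\bf 97} (2014), 191--214.

\bibitem{Br19} S. Brendle, {\em Ricci flow with surgery on manifolds with positive isotropic curvature}, Ann. of Math. {\bf 190} (2019), 465--559.

\bibitem{BN} S. Brendle and K. Naff, {\em Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. {\bf 27} (2023), 153--226.

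\bibitem{BT} S. Brendle and R. Tsiamis, {\em Ricci flow on manifolds with positive isotropic curvature in all dimensions}, arXiv:2610.02325.

\bibitem{CX1} H.-D. Cao and J. Xie, {\em Four-dimensional complete gradient shrinking Ricci solitons with half positive isotropic curvature}, Math. Z. {\bf 305} (2023); arXiv:2211.09091.

\bibitem{CX2} H.-D. Cao and J. Xie, {\em Four-dimensional gradient Ricci solitons with (half) nonnegative isotropic curvature}, arXiv:2403.19627.

\bibitem{CaoZhu} H.-D. Cao and X.-P. Zhu, {\em A complete proof of the Poincar\'e and geometrization conjectures---application of the Hamilton--Perelman theory of the Ricci flow}, Asian J. Math. {\bf 10} (2006), 165--492.

\bibitem{CG} J. Cheeger and D. Gromoll, {\em On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. {\bf 96} (1972), 413--443.

\bibitem{Ch} B.-L. Chen, {\em Strong uniqueness of the Ricci flow}, J. Differential Geom. {\bf 82} (2009), 363--382.

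\bibitem{CTZ} B.-L. Chen, S.-H. Tang and X.-P. Zhu, {\em Complete classification of compact four-manifolds with positive isotropic curvature}, J. Differential Geom. {\bf 91} (2012), 41--80.

\bibitem{CXZ} B.-L. Chen, G. Xu and Z. Zhang, {\em Local pinching estimates in 3-dim Ricci flow}, arXiv:1206.1814.

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, {\em Ricci flow with surgery on four-manifolds with positive isotropic curvature}, J. Differential Geom. {\bf 74} (2006), 177--264.

\bibitem{Cho} J. H. Cho, {\em Pinching cones for positive isotropic curvature in dimensions seven and eight}, arXiv:2608.26598.

\bibitem{CL} J. H. Cho and Y. Li, {\em Ancient solutions to the Ricci flow with isotropic curvature conditions}, Math. Ann. {\bf 387} (2023), 1009--1041.

\bibitem{De} Y. Deng, {\em Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.

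\bibitem{DHP} H. Ding, S. Huang and Z. Peng, {\em On an invariant curvature cone along 4-dimensional Ricci flow}, arXiv:2605.10837.

\bibitem{F1} H. Fang, {\em $O(3)$-symmetry of four-dimensional steady Ricci solitons}, arXiv:2610.36563.

\bibitem{F2} H. Fang, {\em Symmetry and uniqueness of four-dimensional steady Ricci solitons}, arXiv:2612.01639.

\bibitem{Ha86} R. S. Hamilton, {\em Four-manifolds with positive curvature operator}, J. Differential Geom. {\bf 24} (1986), 153--179.

\bibitem{Ha93} R. S. Hamilton, {\em The Harnack estimate for the Ricci flow}, J. Differential Geom. {\bf 37} (1993), 225--243.

\bibitem{Ha95} R. S. Hamilton, {\em The formation of singularities in the Ricci flow}, Surveys in Differential Geometry, Vol. II, International Press, 1995, 7--136.

\bibitem{Ha97} R. S. Hamilton, {\em Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. {\bf 5} (1997), 1--92.

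\bibitem{Iv} T. Ivey, {\em Ricci solitons on compact three-manifolds}, Differential Geom. Appl. {\bf 3} (1993), 301--307.

\bibitem{Lai} Y. Lai, {\em A family of 3d steady gradient solitons that are flying wings}, J. Differential Geom. {\bf 126} (2024), 297--328.

\bibitem{LN} X. Li and L. Ni, {\em K\"ahler--Ricci shrinkers and ancient solutions with nonnegative orthogonal bisectional curvature}, J. Math. Pures Appl. {\bf 138} (2020), 28--45.

\bibitem{LNW} X. Li, L. Ni and K. Wang, {\em Four-dimensional gradient shrinking solitons with positive isotropic curvature}, Int. Math. Res. Not. (2018), 949--959.

\bibitem{MM} M. Micallef and J. D. Moore, {\em Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. {\bf 127} (1988), 199--227.

\bibitem{Pe} G. Perelman, {\em The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

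\end{thebibliography}

\end{document}
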